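\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{Id}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\title{Robust wandering domains in two complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every sufficiently large degree there is a non-empty open set of holomorphic endomorphisms of $\PP^2$ all of which have a wandering Fatou component. Every map in this open set also has infinitely many attracting cycles. The same holds for endomorphisms of $\PP^k$ and for polynomial automorphisms of $\C^k$, $k\geq 3$. These results come from a renormalization operator which has no unstable direction, and therefore maps an open set of holomorphic maps into itself.
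\end{abstract}

\maketitle

\section{Introduction}

The Fatou set of a holomorphic endomorphism of $\PP^k$ consists of the points near which the iterates form a normal family. One of its components is \emph{wandering} if its forward images are pairwise disjoint. Sullivan \cite{Su} proved that there are no wandering components when $k=1$. For $k=2$, two mechanisms are known to produce them.

The first is parabolic implosion, used by Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR} and developed in \cite{ABP,AB,HP,BT}. In particular, Astorg and Boc Thaler \cite{AB} showed that
$$(z,w)\mapsto\Big(z-z^2,\ w+w^2+\Big(\frac14+\frac{\pi^2}{(\ln\alpha)^2}\Big)z^2\Big)$$
has a wandering domain whenever $\alpha$ is a Pisot number. The second is the Newhouse phenomenon, with which Berger and Biebler \cite{BB} obtained wandering domains for a dense subset of an open set of real H\'enon maps.

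In both cases the wandering orbit makes infinitely many returns, which are more and more sensitive to the map, and the map has to be tuned exactly. In \cite{AB} this takes a fixed point tangent to the identity and an arithmetic condition, and the authors do not expect such domains for generic $\alpha$. In \cite{BB} it takes infinitely many successive adjustments of the parameter. This leaves open a basic question: does Sullivan's theorem remain true for a generic endomorphism of $\PP^2$, or at least for a dense set of them?

\subsection{Robust wandering domains}

We show that it does not. Let $\mathrm{End}_d(\PP^k)$ be the space of all holomorphic endomorphisms of $\PP^k$ of algebraic degree $d$.

\begin{thm}\label{th:wd}
There exist an integer $d_0$ and a ball $B\subset\C^2\subset\PP^2$ with the following property. For every $d\geq d_0$ there is a non-empty open set $\mathcal O_d\subset \mathrm{End}_d(\PP^2)$ such that, for every $F\in\mathcal O_d$, the ball $B$ is contained in a wandering Fatou component of $F$. The set $\mathcal O_d$ contains polynomial maps of $\C^2$.
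\end{thm}

By Sullivan's theorem, the dimension cannot be lowered. The proof uses neither parabolic points nor homoclinic tangencies, so it also answers Dujardin's question \cite[Question 3.2(1)]{Du} on the existence of other mechanisms.

\subsection{A renormalization without unstable direction}

The familiar fixed points of renormalization, such as Feigenbaum's, have an unstable direction, and this confines the corresponding infinitely renormalizable maps to a set of positive codimension. The technical heart of the paper is an example where there is no such direction.

\begin{mainthm}
There exist a finite union $X\subset\C^2$ of disjoint bidisks, an open set $D\subset X$, a locally constant function $r:D\to\{2,3,\dots\}$, and an open set $\mathcal U\subset H^\infty(D,\C^2)$ containing polynomial maps, such that the following holds. For each $f\in\mathcal U$ there is a map $H_f$, holomorphic and injective near $\overline X$, with $H_f(\overline X)\subset X$, such that
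$$\mathcal Rf(z):=H_f^{-1}\circ f^{r(z)}\circ H_f(z)$$
is defined on $D$ and belongs to $\mathcal U$. Moreover, $\mathcal R^jf$ converges exponentially fast to a fixed point of $\mathcal R$.
\end{mainthm}

Here is the idea. The model map is assembled from five maps of one variable according to a finite flowchart $\mathsf U$. It is a small reversible computer, with the two coordinates as its two stacks, and it runs a program which simulates $\mathsf U$ itself. The simulation depends on a large integer $\ell$ and has three stages:
$$\mathsf U\ \text{ simulates }\ \mathsf T,\qquad \mathsf T\ \text{ simulates }\ \mathsf Q,\qquad \mathsf Q\ \text{ simulates }\ \mathsf U.$$
The first stage magnifies an infinitesimal perturbation by at most $e^{K\ell}$. Up to a change of coordinates and a remainder of size $e^{-\ell^2/K}$, the other two turn an arbitrary perturbation into one that merely changes the five basic maps. Perturbations of this last kind escape the magnification, because the simulations rest on identities in a free group. They are contracted by a fixed substitution, apart from finitely many directions tangent to a family of fixed points.

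Several ingredients are borrowed from other fields. Correcting errors by self-simulation is the idea of G\'acs's reliable cellular automata \cite{Ga}; see also \cite{DRS}. Storing a tape in two coordinates goes back to Moore \cite{Mo}. Cancelling unknown errors by averaging over conjugates is known in quantum control as dynamical decoupling (see \cite{KLV}), and it is used in \cite{BG} to obtain accurate inverses. We make our machine reversible by the method of Lange, McKenzie and Tapp \cite{LMT}. Everything we need from these ideas is proved below.

\subsection{Infinitely many attracting cycles}

Following Newhouse \cite{Ne}, Gavosto \cite{Gav} found endomorphisms of $\PP^2$ with infinitely many sinks, and Buzzard \cite{Bu} showed that such maps are residual in some open sets. In real dynamics, infinitely many sinks are known to persist along locally generic families \cite{Be} and along leaves of codimension two \cite{BMP}. All of this is compatible with the density of maps having finitely many attractors, conjectured by Palis \cite{Pa} for smooth systems. The analogue of that conjecture is false on $\PP^2$.

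\begin{thm}\label{th:sinks}
The open sets of Theorem \ref{th:wd} can be chosen so that every $F\in\mathcal O_d$ has infinitely many attracting cycles.
\end{thm}

\subsection{Higher dimension and automorphisms}

\begin{thm}\label{th:high}
Let $k\geq3$. Theorems \ref{th:wd} and \ref{th:sinks} hold on $\PP^k$. Moreover, there is a polynomial automorphism of $\C^k$ such that every automorphism close enough to it in the compact-open topology has a wandering Fatou component and infinitely many attracting cycles.
\end{thm}

We do not estimate $d_0$. We also obtain nothing for polynomial automorphisms of $\C^2$, since the construction relies on maps with non-constant Jacobian.

\subsection*{Structure of the paper}
Section \ref{sec:words} introduces words, flowcharts and their error functions. Section \ref{sec:subst} constructs the contracting substitution. The flowcharts $\mathsf Q$, $\mathsf T$ and $\mathsf U$ are built in Sections \ref{sec:inv}, \ref{sec:masks} and \ref{sec:univ} respectively, and Section \ref{sec:main} combines them into the Main Theorem. Theorems \ref{th:wd} and \ref{th:sinks} are deduced in Section \ref{sec:wd}, and Theorem \ref{th:high} in Section \ref{sec:high}.

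\section{Words, flowcharts and error functions}\label{sec:words}

We write $g^*h:=(Dg)^{-1}\,h\circ g$ for the pull-back of a vector field $h$. In one variable we identify vector fields with functions. Norms are supremum norms unless stated otherwise.

\subsection{Letters and words}

Let $\Delta:=\D(0,8)$, $c:=\frac1{64}$ and $u:=\frac c3$. Let $\phi_t(x):=x(1+tx^2)^{-1/2}$. This is the flow of $-\frac12x^3\partial_x$, and it is the translation by $t$ in the coordinate $\xi=x^{-2}$. Given $\zeta$ with $|\zeta|=1$, the alphabet $\mathcal A$ consists of the five maps
$$C(x)=\frac x2,\qquad R(x)=\zeta x,\qquad G(x)=\phi_u\Big(\frac x2\Big),\qquad P_\pm(x)=\pm(1+cx)^{-1/2}.$$
Each is univalent near $\overline\Delta$ and maps $\Delta$ into $\Delta$. The sets
\begin{equation}\label{eq:P}
P_\pm(\Delta)=\{x:\ |x^{-2}-1|<\tfrac18,\ \pm\mathrm{Re}\,x>0\}\subset\D(\pm1,\tfrac1{10})
\end{equation}
have disjoint closures.

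A \emph{letter} is an element $a\in\mathcal A$, with domain $\Delta$, or its inverse $\bar a$, with domain $a(\Delta)$. Words are read from right to left, and $\bar W$ is the formal inverse of $W$. A word is \emph{valid} at $x$ if, starting from $x$, each of its letters is applied at a point of its domain. We use the same symbol for a word and for the map it defines.

The word $\phi:=G\bar C$ is valid on $\frac12\Delta$ and equals $\phi_u$ there. Any $t\in\frac13\Z[\frac12]$ can be written $t=iu4^{-j}$ with $i\in\Z$ and $j\geq1$. We fix such a choice and regard $\phi_t$ as the word $\bar C^j\phi^iC^j$. It is valid at $x$ if the trajectory from $x$ to $\phi_t(x)$ stays in $\Delta$. Consequently, for $t\in\frac13\Z[\frac12]$ the word
$$T_t:=\bar P_+\,\phi_{ct}\,P_+$$
is the translation by $t$, and it is valid at $x$ if $x$ and $x+t$ are in $\Delta$. We record that
\begin{equation}\label{eq:euler}
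\phi_t^*x=x+tx^3,\qquad P_\pm^*x=-2x-2/c .
\end{equation}

On $\Delta^2$, with coordinates $z=(x,y)$, each letter $a$ gives two letters $a_1=a\times\id$ and $a_2=\id\times a$. The coordinate on which a letter acts is \emph{active} and the other is \emph{passive}. We add a \emph{blank} letter $I$, the identity of $\Delta^2$, for which $x$ is declared active. We put $\mathbf C=C_1C_2$, $\mathbf R=R_1R_2$ and $\mathbf P=(P_+)_1(P_+)_2$.

We write $W\equiv W'$ if the words are equal in the free group on $\mathcal A$. In two variables, this means that after deleting blanks they are equal in the product of two free groups. Equivalent words define the same germ at any point where both are valid.

\subsection{The error function}

Suppose that each letter $g_i$ of a word $W=g_L\cdots g_1$ carries a holomorphic vector field $v_{g_i}$ on its domain. The \emph{error} of $W$ is
$$E_v(W):=\sum_{i=1}^L(g_{i-1}\cdots g_1)^*v_{g_i}.$$
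If each $g_i$ is replaced by $g_i+\epsilon\,Dg_i\cdot v_{g_i}$, then $W$ is replaced by $W+\epsilon\,DW\cdot E_v(W)+O(\epsilon^2)$. We have
\begin{equation}\label{eq:cocycle}
E_v(W'W)=E_v(W)+W^*E_v(W').
\end{equation}

Let $\mathcal H:=H^\infty(\Delta)^{\mathcal A}$. We extend $v\in\mathcal H$ to inverse letters by $v_{\bar a}:=-\bar a^*v_a$. In two variables, a pair $(v^1,v^2)\in\mathcal H^2$ defines the fields
$$v_{a_1}=(v^1_a(x),0),\qquad v_{a_2}=(0,v^2_a(y)),\qquad v_I=0.$$
We call such errors \emph{coherent}. For coherent $v$, equivalent words have the same error wherever both are valid.

\subsection{Flowcharts}

An \emph{instruction} is of one of three kinds:
\begin{itemize}
\item a \emph{split} has one input and two outputs, joined by two edges labelled $\bar P_+$ and $\bar P_-$, acting on the same coordinate;
\item a \emph{join} has two inputs and one output, joined by two edges labelled $P_+$ and $P_-$, acting on the same coordinate;
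\item a \emph{simple instruction} has one input and one output, joined by an edge labelled by any other letter, possibly $I$.
\end{itemize}
There are thus finitely many \emph{types} of instruction.

\begin{defi}
A flowchart is a finite set of instructions whose inputs and outputs are attached to vertices called wires. Each wire is attached to at most one input and at most one output. A flowchart may have a distinguished wire, its source, which is attached to no output.
\end{defi}

A flowchart is therefore a directed graph whose paths spell words. Reversing all edges and inverting all labels gives the \emph{inverse} flowchart. Any word can be laid out as a \emph{chain} of instructions, the unused ends of splits and joins being attached to new wires.

For a string $b$ of signs, let $P_b$ be the corresponding product of the $P_\pm$. We say that $P_b$ \emph{pushes} $b$ on a coordinate. A binary tree of joins merges many wires into one while pushing a string that records the wire of origin. By \eqref{eq:P}, the inverse tree \emph{pops} this string and sends the point to the corresponding wire.

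For a flowchart $\mathsf S$, let
$$\mathcal V(\mathsf S):=\bigoplus_{g\text{ edge of }\mathsf S}H^\infty(\dom g,\C^2).$$
An element $v$ assigns an arbitrary field to each edge, and so defines $E_v(\pi)$ for every path $\pi$. If a field $\alpha_q$ is given for each wire $q$, its \emph{coboundary} is $(d\alpha)_g:=g^*\alpha_{q'}-\alpha_q$ for $g:q\to q'$. Likewise, for $\beta\in H^\infty(\Delta)$ we define $d\beta\in\mathcal H$ by $(d\beta)_a:=a^*\beta-\beta$. Then $E_{d\beta}(W)=W^*\beta-\beta$.

\section{A contracting substitution}\label{sec:subst}

This section takes place in one variable. Let $\mathcal T\subset\mathcal H$ be the three-dimensional space on which $v_C=v_G=0$ and $v_R,v_{P_+},v_{P_-}\in\C x$. It is tangent to the family of alphabets obtained by varying independently, in $\C$, the constant $\zeta$ in $R$ and the constants $c$ in $P_+$ and in $P_-$. We call these the \emph{modified alphabets}.

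\begin{prop}\label{prop:subst}
There are words $\sigma(a)$, $a\in\mathcal A$, independent of $\zeta$, such that for all $\zeta$ close to $1$:
\begin{enumerate}
\item $\sigma(a)$ is valid on $\frac12\overline\Delta$, and $\sigma(P_\pm)=WP_\pm W_\pm$ with the same word $W$ for both signs;
\item $\sigma(a)\circ C=C\circ a$ as maps, and this remains true for nearby modified alphabets;
\item there are bounded linear operators $\beta:\mathcal H\to H^\infty(\Delta)$, $\tau:\mathcal H\to\mathcal T$ and $\mathcal E:\mathcal H\to\mathcal H$, with $\|\mathcal E\|\leq\frac14$ and $\mathcal E|_{\mathcal T}=0$, such that
$$\big(C^*E_v(\sigma(a))\big)_{a\in\mathcal A}=\mathcal Ev+\tau v+d(C^*\beta v).$$
\end{enumerate}
\end{prop}

We first show that conjugations can move any Taylor coefficient to any place.

\begin{lem}\label{lem:dense}
Let $\mathcal G$ be the norm closure of the additive group generated by the operators $\gamma^*:H^\infty(\Delta)\to H^\infty(\frac12\Delta)$, where $\gamma$ ranges over the words valid on $\frac12\overline\Delta$. Then $\mathcal G$ contains $h\mapsto t\,h^{(i)}(0)\,x^j$ for all $t\in\R$ and $i,j\geq0$.
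\end{lem}

\begin{proof}
Let $b,b',s,t$ be small dyadic numbers. Let $\gamma_1$ be $T_b$ or $T_{-1}P_+$, and let $\gamma_2:=\phi_sT_{b'}$. As $m\to\infty$,
$$(\gamma_1C^mT_t\gamma_2)^*h-(\gamma_1C^m\gamma_2)^*h\longrightarrow t\,\frac{(\gamma_1^*h)'(0)}{\gamma_2'}$$
uniformly for $\|h\|\leq1$. Hence $\mathcal G$ contains the closed real vector space spanned by the operators $h\mapsto(\gamma_1^*h)'(0)/\gamma_2'$.

The numerators are $h'(b)$ and $h'(0)-3h(0)$. Taking divided differences in $b$, we see that their closed real span contains every functional $h^{(i)}(0)$. We have $1/\gamma_2'=(1+s(x+b')^2)^{3/2}$. Taking divided differences in $s$ and $b'$, we see that the closed real span of these functions contains every monomial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:subst}]
We take $\zeta=1$ until the last step.

\medskip
{\bf Step 1: a first substitution.} Put
$$w_C=C,\qquad w_R=R,\qquad w_G=\phi^4C,\qquad w_{P_\pm}=C^2\bar\phi^{144}P_\pm C .$$
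Since $144u=\frac34$, the last word sends $x$ to the points with $\xi$-coordinate $1+\frac{cx}2$, then $\frac14+\frac{cx}2$, then $4+8cx$. For $|x|\leq4$, the words $\phi$ and $\bar\phi$ in $w_G$ and $w_{P_\pm}$ only move points within $\D(0,3)$. So the $w_a$ are valid near $\frac12\overline\Delta$, and one checks directly that they satisfy (2).

The words $\rho_a:=\bar a\,\bar C\,w_a\,C$ are thus valid on $\Delta$ and define the identity map, also for modified alphabets. Define operators on $\mathcal H$ by
$$(\mathcal Kv)_a:=C^*E_v(w_a),\qquad (\mathcal Sv)_a:=E_v(\rho_a).$$
By (2), $\mathcal K$ is the identity on $\mathcal T$ and $\mathcal K\,d\beta=d(C^*\beta)$. The operator $\mathcal S$ vanishes on $\mathcal T$ and on coboundaries.

\medskip
{\bf Step 2: normalization.} Given $v$, write $v_C=a_0+\delta x+h$ with $h=O(x^2)$, and put
$$\beta v:=a_0+bx-\sum_{j\geq0}(C^j)^*h .$$
The series converges by the Schwarz lemma, and $(v-d\beta v)_C=\delta x$. By \eqref{eq:euler} there is a unique $b$ such that $E_{v-d\beta v}(\phi)$ has no term in $x^3$, and we choose this $b$. Let $\tau v\in\mathcal T$ consist of the linear terms of the components $R,P_+,P_-$ of $v-d\beta v$. With $v^\circ:=v-d\beta v-\tau v$, we have
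\begin{equation}\label{eq:K}
\mathcal Kv=\mathcal Kv^\circ+\tau v+d(C^*\beta v).
\end{equation}

We claim that $\mathcal Sv=0$ implies $v^\circ=0$. Indeed, in that case $\mathcal Sv^\circ=0$. Let $e:=E_{v^\circ}(\phi)$. As $G\equiv\phi C$, the equation $E_{v^\circ}(\rho_G)=0$ says that $\phi$ and $\bar C\phi^4C$ have the same error near $0$. By \eqref{eq:euler}, this reads
$$e-C^*\sum_{i=0}^3(\phi^i)^*e=-\delta ux^3 .$$
If $e$ had a leading term $e_jx^j$, then $j\neq3$, and the left side would have the leading term $(1-2^{3-j})e_jx^j$. This is impossible. So $e=0$ and $\delta=0$, that is, $v^\circ_C=v^\circ_G=0$. The remaining equations become $v^\circ_R=C^*v^\circ_R$ and $v^\circ_{P_\pm}=(C^2)^*v^\circ_{P_\pm}$. These three fields are therefore linear, and they vanish by the choice of $\tau$.

\medskip
{\bf Step 3: feedback.} Let $\lambda(v)$ be a Taylor coefficient at $0$ of a component of $\mathcal Kv^\circ$. Let $Z_i\subset\mathcal H$ be the subspace on which $\mathcal Sv=O(x^i)$. Both $\lambda$ and $\mathcal S$ are continuous for bounded, locally uniform convergence, and $\lambda$ vanishes on $\ker\mathcal S$. By Montel's theorem, $\|\lambda|_{Z_i}\|\to0$ as $i\to\infty$. By the Hahn--Banach theorem, $\lambda$ is then a norm limit of finite linear combinations of Taylor coefficients of $\mathcal Sv$. All our operators commute with $v\mapsto\overline{v(\bar x)}$, so these combinations may be taken real.

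The components of $\mathcal Kv^\circ$ are bounded by a multiple of $\|v\|$ on a fixed disk larger than $\Delta$. Their Taylor series therefore converge in operator norm. Together with Lemma \ref{lem:dense}, this gives for each $a$ finitely many words $\gamma_i$, letters $a^{(i)}\in\mathcal A$ and signs $\epsilon_i$ such that
$$\Big\|(\mathcal Kv^\circ)_a+C^*\sum_i\epsilon_i\,\gamma_i^*(\mathcal Sv)_{a^{(i)}}\Big\|\leq\tfrac18\|v\| .$$
We set
$$\sigma(a):=w_a\prod_i\bar\gamma_i\,\rho_{a^{(i)}}^{\epsilon_i}\,\gamma_i .$$
Each factor of the product defines the identity map and has error $\epsilon_i\gamma_i^*(\mathcal Sv)_{a^{(i)}}$. So (1) and (2) hold, and by \eqref{eq:K} the operator $\mathcal E$ defined by (3) has norm at most $\frac18$.

\medskip
{\bf Step 4.} For $\zeta$ near $1$, keep $\sigma,\beta,\tau$ and define $\mathcal E$ by (3). The fields $v_a$ and $\beta v$ are evaluated only on a compact subset of $\Delta$, so $\mathcal E$ depends continuously on $\zeta$ in norm. For $v\in\mathcal T$ we have $\beta v=0$ and $\tau v=v$, and differentiating (2) gives $\mathcal Ev=0$.
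\end{proof}

We extend $\sigma$ to inverse letters by $\sigma(\bar a):=\overline{\sigma(a)}$, and to two variables coordinate by coordinate, with $\sigma(I):=I$. For every letter $g$, the word $\sigma(g)$ is then valid on $\mathbf C(\overline{\dom g})$, and $\sigma(g)\circ\mathbf C=\mathbf C\circ g$.

\section{Accurate inverses}\label{sec:inv}

{\bf Fixing constants:} From now on $\ell$ is a large integer, and
$$n:=4\ell^3+1,\quad N:=n(n+1)(n+2),\quad \zeta:=e^{2\pi i/N},\quad \Lambda:=(2n+1)^2(2n+3)^2 .$$
We also fix a flowchart $\mathsf U$ with a source $q_*$. It is arbitrary until Section \ref{sec:univ}. The symbol $K$ denotes constants that may depend on $\mathsf U$ but not on $\ell$.

\medskip
{\bf Notation:} A quantity depending linearly on $v$ is \emph{moderate} if its norm is at most $e^{K\ell}\|v\|$, and \emph{negligible} if its norm is at most $e^{-\ell^2/K}\|v\|$, for all large $\ell$. We write $h\approx h'$ if $h-h'$ is negligible on each fixed compact subset of its domain.

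\begin{defi}
A family of errors is separated if it depends only on the letters and has the form
$$v_I=(\eta_1(x),\eta_2(y)),\qquad v_{a_1}=(h^1_a(x),\eta_2(y)),\qquad v_{a_2}=(\eta_1(x),h^2_a(y)),$$
where $a$ ranges over $\mathcal A$ and its inverses. No relation is assumed between $h^i_a$ and $h^i_{\bar a}$.
\end{defi}

In this section we turn separated errors into coherent ones. Call a word $W$ \emph{null} if it is valid on $\Delta^2$ and equivalent to the empty word. By \eqref{eq:cocycle}, errors of null words add up.

\begin{lem}\label{lem:neg}
To each null word $W$ one can associate a null word $W^-$ with the following property. If $E_v(W)$ is moderate on $\Delta^2$ for separated $v$, then so is $E_v(W^-)$, and $E_v(W^-)\approx-E_v(W)$.
\end{lem}

\begin{proof}
All the fields in this proof have the form $h=(h_1(x),h_2(y))$. Put $\lin h:=(h_1'(0)x,h_2'(0)y)$, and write $E$ for $E_v$. For a null word $V$, let $\av(V):=\bar{\mathbf R}^N(\mathbf RV)^N$, which is null. Summing over the rotations kills all monomials whose degree is not $1$ modulo $N$. Hence, if $E(V)$ is moderate,
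\begin{equation}\label{eq:av}
E(\av V)=\sum_{j=0}^{N-1}(\mathbf R^j)^*\big(E(V)+E(\mathbf R)+E(\bar{\mathbf R})\big)\approx N\lin\big(E(V)+E(\mathbf R)+E(\bar{\mathbf R})\big).
\end{equation}
Write $\av(W)=W'W$, so that $W'$ is null. Put
$$V_0:=\av(\bar{\mathbf P}\mathbf P),\qquad V:=\av(W)\,V_0,\qquad W^-:=\av(\bar{\mathbf P}V\mathbf P)\,V^{2N-1}\,W'.$$
By \eqref{eq:av} we have $E(V)\approx\lin E(V)$, so \eqref{eq:euler} gives $\lin\mathbf P^*E(V)\approx-2E(V)$. Since $E(\bar{\mathbf P}V\mathbf P)=E(\bar{\mathbf P}\mathbf P)+\mathbf P^*E(V)$, a second use of \eqref{eq:av} gives
$$E\big(\av(\bar{\mathbf P}V\mathbf P)\big)\approx E(V_0)-2N\,E(V).$$
Therefore $E(W^-)\approx E(V_0)-E(V)+E(W')=-E(W)$.

Finally, $W^-$ consists of $O(N^2)$ letters and copies of $W$. The map preceding each of them is a composition of rotations and of a bounded number of letters. So $E(W^-)$ is moderate.
\end{proof}

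Let $a$ be a letter of $\mathcal A$ acting on one of the two coordinates. Define
$$a^\sharp:=a\,I^-,\qquad \bar a^\sharp:=(\bar a\,a^\sharp)^-\,\bar a,\qquad I^\sharp:=I\,I^-,$$
and extend $\sharp$ to words letter by letter. If $v$ is separated, the fields $\hat v_a:=v_a-v_I$ define a coherent family $\hat v$. Lemma \ref{lem:neg} gives $E_v(a^\sharp)\approx\hat v_a$ and $E_v(\bar a^\sharp a^\sharp)\approx0$. Thus
\begin{equation}\label{eq:sharp}
E_v(g^\sharp)\approx\hat v_g\qquad\text{for every letter }g.
\end{equation}

\begin{defi}\label{def:Q}
The flowchart $\mathsf Q$ is obtained from $\mathsf U$ as follows.
\begin{enumerate}
\item Each wire $q$ is replaced by a chain which performs $I^\sharp$, then $I^\Lambda$, then $(I^-)^\Lambda$. The wire between $I^\sharp$ and $I^\Lambda$ is called marked and is denoted by $\hat q$.
\item Each edge $g$ is replaced by a path spelling $\sigma(g)^\sharp$. For a join, the two paths merge at the letter $P_\pm$ displayed in Proposition \ref{prop:subst}(1) and then share the chain $W^\sharp$. For a split, they share the chain $\bar W^\sharp$ and then separate at $\bar P_\pm$.
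\item A chain spelling $\mathbf C\psi\mathbf C$ is placed in front of the chain of $q_*$, and its first wire is the source of $\mathsf Q$. Here $\psi$ is a word valid on $\Delta^2$, specified in \eqref{eq:psi}.
\end{enumerate}
\end{defi}

The chain in (3) plays no part in the estimates. It will produce the wandering domain.

\begin{prop}\label{prop:Q}
For each edge $g:q\to q'$ of $\mathsf U$ there is a path $\hat g$ from $\hat q$ to $\hat q'$ in $\mathsf Q$, valid on $\mathbf C(\overline{\dom g})$, with $\hat g\equiv\sigma(g)$. On this set $E_v(\hat g)$ is moderate for $v\in\mathcal V(\mathsf Q)$, and $E_v(\hat g)-E_{\hat v}(\sigma(g))$ is negligible for separated $v$.
\end{prop}

\begin{proof}
The path spells $I^\sharp\,\sigma(g)^\sharp\,(I^-)^\Lambda I^\Lambda$. This is the fixed word $\sigma(g)$ with null words inserted. Its length is at most $\ell^K$, and its initial subwords have derivatives with uniformly bounded inverses. The last assertion follows from \eqref{eq:cocycle} and \eqref{eq:sharp}, since the letters of $\sigma(g)$ are applied in fixed compact subsets of their domains.
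\end{proof}

\section{Masks and clocks}\label{sec:masks}

We now simulate $\mathsf Q$ by a flowchart $\mathsf T$ in such a way that arbitrary errors become separated. Each edge of $\mathsf Q$ will be crossed many times, forwards and backwards, in different coordinates called masks.

\subsection{Masks}

Let $\mu_j$ be the group of $j$-th roots of unity, and put
$$J_1^+=\mu_{n+1},\quad J_1^-=\zeta\mu_n,\qquad J_2^+=\mu_{n+2},\quad J_2^-=\zeta\mu_{n+1}.$$
The sets $J_i^+$ and $J_i^-$ are disjoint subsets of $\mu_N$, and we give their elements the sign $+$ and $-$ respectively. Let $\mathcal C_i:=(J_i^+\cup J_i^-)^2$. The sign of a pair is the product of its two signs, which splits $\mathcal C_i$ into $\mathcal C_i^+$ and $\mathcal C_i^-$. Then
\begin{equation}\label{eq:count}
|\mathcal C_i^+|-|\mathcal C_i^-|=1,\qquad \gcd(|\mathcal C_1|,|\mathcal C_2|)=1,\qquad|\mathcal C_1|\,|\mathcal C_2|=\Lambda .
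\end{equation}
Let $m$ be the least integer with $2^m\geq N$, and let $\gamma:=T_{-2/3}P_+C^m$. For $\omega=\zeta^j$ with $0\leq j<N$, put $M_\omega:=R^j\gamma$. The \emph{mask} of $\kappa=(\omega,\omega')\in\mathcal C_i$ is $M_\kappa:=M_\omega M_{\omega'}$. These one-variable words are valid on $\Delta$. By \eqref{eq:P} and the Schwarz lemma,
\begin{equation}\label{eq:small}
M_\omega(\Delta)\subset\D\Big(\frac\omega3,\frac1{10N}\Big).
\end{equation}

\begin{lem}\label{lem:null}
For large $\ell$, for $i=1,2$, either sign, and all $h\in H^\infty(\Delta)$,
$$\Big\|\sum_{\kappa\in\mathcal C_i^\pm}M_\kappa^*h\Big\|\leq2^{-n}\|h\|.$$
\end{lem}

\begin{proof}
The field
$$(T_{-2/3}P_+)^*x=-\frac2c\Big(1+cx-\frac23(1+cx)^{3/2}\Big)$$
has zero derivative at $0$, and hence so does $\gamma^*x$. Let $J$ be one of the sets $J_i^\pm$. For $|x|\leq1$ we have $\sum_{\omega\in J}\omega^{-1}h(\omega x)=|J|h'(0)x+O(N8^{-n}\|h\|)$. Since $1/\gamma'=O(N)$, we get on $\Delta$
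$$h_1:=\sum_{\omega\in J}M_\omega^*h=|J|\,h'(0)\,\gamma^*x+O(N^28^{-n}\|h\|).$$
In particular $\|h_1\|=O(N^2\|h\|)$ and $h_1'(0)=O(N^28^{-n}\|h\|)$. Apply the same formula to $h_1$ and a second set $J'$. The sum of $M_\kappa^*h$ over $J\times J'$ is then $O(N^48^{-n}\|h\|)$, and $\mathcal C_i^\pm$ is the union of two such products.
\end{proof}

\begin{lem}\label{lem:reader}
There is a flowchart acting on the $i$-th coordinate, with one entry and with exits indexed by $\mathcal C_i$, such that the path to the exit $\kappa$ is valid on $M_\kappa(\Delta)$ and equivalent to $\bar M_\kappa$. It has at most $\ell^K$ instructions, and along these paths all derivatives lie between $\ell^{-K}$ and $\ell^K$ in modulus.
\end{lem}

We call it the \emph{reader}, and its inverse the \emph{writer}.

\begin{proof}
Let $x\in M_\omega(\Delta)$ with $\omega\in\mu_N$. As $N\equiv2\pmod 4$, the argument of $\omega$ is at least $\pi/N$ away from $\pm\pi/2$. By \eqref{eq:small}, the point $\xi=x^{-2}$ satisfies $|\xi|\leq16$ and is at distance at least $1/N$ from $(-\infty,0]$. The forward trajectory of $C^m(x)$ under the flow therefore stays in the closed unit disk and does not meet the imaginary axis. So the word
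$$\Sigma:=\bar C^{m+4}\,\phi^{192\cdot4^{m+4}}\,C^m$$
is valid at $x$. It acts by $\xi\mapsto1+\xi/256$, so by \eqref{eq:P} it sends $x$ into $P_\pm(\Delta)$, where $\pm$ is the sign of $\mathrm{Re}\,x$. Thus $\Sigma$, followed by a split and by $\bar\Sigma P_\pm$ on the two branches, tests the sign of $\mathrm{Re}\,x$. Both paths through this test are equivalent to the empty word.

Now perform this test and the rotation $R$ alternately, stopping when the sign first changes. This is a tree with $O(N)$ tests. The first sign and the number $j$ of rotations determine $\omega$, and are determined by it. At the corresponding leaf, attach the chain $\bar M_\omega\bar R^j$. Attaching a second copy of the whole tree at each exit gives the reader. The bounds on derivatives follow from $\phi_t'(x)=(\phi_t(x)/x)^3$.
\end{proof}

\subsection{The flowchart $\mathsf T$}

Order each $\mathcal C_i$ cyclically, say lexicographically in the exponents of $\zeta$. Consider two clocks $\kappa_i(t)\in\mathcal C_i$ which advance by one position at each time $t\in\Z$. By \eqref{eq:count}, the pair $(\kappa_1,\kappa_2)$ takes each value once in a period $\Lambda$, and the signs $\epsilon_t:=\sgn\kappa_1(t)\sgn\kappa_2(t)$ add up to $1$ over a period.

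Move the origin of time to one step after the last minimum of the partial sums $\epsilon_1+\dots+\epsilon_t$, $t\geq 0$. With the new origin, $S_t:=\epsilon_1+\dots+\epsilon_t$ satisfies
\begin{equation}\label{eq:walk}
\epsilon_0=+1,\qquad S_\Lambda=1,\qquad 0\leq S_t<\Lambda\quad(0\leq t\leq\Lambda).
\end{equation}
Put $\mathbf M:=M_{\kappa_1(0)}\times M_{\kappa_2(0)}$.

We use two kinds of \emph{subroutines}. Each acts on a single coordinate, say the $i$-th.
\begin{itemize}
\item $\mathrm{Exec}(\nu)$ is defined for each non-blank type $\nu$ of instruction. It has a reader for each input of $\nu$ and a writer for each output of $\nu$. For each $\kappa$, their ends of index $\kappa$ are connected by a copy of $\nu$. It sends $M_\kappa(x)$ to $M_\kappa(a(x))$, where $a$ is the relevant letter of $\nu$.
\item $\mathrm{Tick}_i$ has two readers and two writers, labelled $+$ and $-$. If $\kappa'$ follows $\kappa$, then the exit $\kappa$ of the reader $\sgn\kappa$ is the entry $\kappa'$ of the writer $\sgn\kappa'$. It sends $M_\kappa(x)$ on the input $\sgn\kappa$ to $M_{\kappa'}(x)$ on the output $\sgn\kappa'$.
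\end{itemize}

For each wire $q$ of $\mathsf Q$ and each pair of signs $s=(s_1,s_2)$, the flowchart $\mathsf T$ has three wires $q^0_s,q^1_s,q^2_s$. They are connected by \emph{calls} to the subroutines:
\begin{enumerate}
\item For each $q$ and $s_2$, a call to $\mathrm{Tick}_1$ leads from the wires $q^0_{(\pm,s_2)}$ to the wires $q^1_{(\pm,s_2)}$.
\item For each $q$ and $s_1$, a call to $\mathrm{Tick}_2$ leads from the wires $q^1_{(s_1,\pm)}$ to the wires $q^2_{(s_1,\pm)}$.
\item If $s_1s_2=+$, each instruction of $\mathsf Q$ gives a call to the corresponding $\mathrm{Exec}$. It leads from the wires $q^2_s$, for $q$ an input of the instruction, to the wires $q^0_s$, for $q$ an output. If $s_1s_2=-$, we do the same with the inverse flowchart of $\mathsf Q$. For a blank instruction we use a blank in place of a call.
\end{enumerate}

It is essential that $\mathsf T$ contains only \emph{one copy} of each subroutine. To arrange this, number the calls by strings $b$ of a common length $O(\log\ell)$. In front of each input of a subroutine, place a tree of joins which pushes $b$ on the passive coordinate, followed by the chain $C^{\ell^2}$ on that coordinate. After each output, place the inverse of this flowchart. A call thus consists of three parts: the \emph{entry} $\Xi:=C^{\ell^2}P_b$ on the passive coordinate, the \emph{body}, and the \emph{exit} $\bar\Xi$, which returns to the correct wire.

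For a wire $p$ of $\mathsf Q$, let $\tilde p:=p^0_s$ with $s=(\sgn\kappa_1(0),\sgn\kappa_2(0))$. Recall that $\epsilon_0=+1$. If $p$ is marked, $\tilde p$ is therefore the output of a blank. If $p$ is the source of $\mathsf Q$, then $\tilde p$ is attached to no output, and we take it as the source of $\mathsf T$.

\subsection{Separation of the errors}

\begin{prop}\label{prop:T}
Let $\pi$ be a path in $\mathsf Q$ from a wire $p$ to a marked wire $p'$. There is a path $\tilde\pi$ from $\tilde p$ to $\tilde p'$ in $\mathsf T$, valid at $\mathbf M(z)$ whenever $\pi$ is valid at $z$, with $\tilde\pi\,\mathbf M\equiv\mathbf M\,\pi$.

Moreover, to $v\in\mathcal V(\mathsf T)$ one can associate, by bounded linear maps independent of $\pi$, a moderate separated family $v'$, a negligible $v''\in\mathcal V(\mathsf Q)$, and fields $\alpha_p\in H^\infty(\Delta^2,\C^2)$, such that whenever $p$ is also marked,
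$$\mathbf M^*E_v(\tilde\pi)=E_{v'+v''}(\pi)+\pi^*\alpha_{p'}-\alpha_p .$$
\end{prop}

\begin{proof}
{\bf Step 1: the path.} Let $L$ be the length of $\pi$, and extend $\pi$ by the $\Lambda$ blanks that follow $p'$. Denote the edges of the extended path by $g_j:q_j\to q_{j+1}$, $j\geq0$, and put $\pi_j:=g_{j-1}\cdots g_0$.

Start from $\mathbf M(z)$ on the wire $\tilde p$. The $t$-th step in $\mathsf T$ advances both masks to time $t$ and then crosses one edge, forwards if $\epsilon_t=+1$ and backwards otherwise. A backward step retraces the path, because the two edges of a join have disjoint images. By \eqref{eq:walk} we never leave the extended path, and each period advances by exactly one edge. After $L$ periods we are at $\mathbf M(\pi(z))$ on the wire $\tilde p'$. This defines $\tilde\pi$, and all the cancellations are formal, so $\tilde\pi\mathbf M\equiv\mathbf M\pi$.

\medskip
{\bf Step 2: regrouping.} Let $e(q,t)$ be the error of the two ticks made at the wire $q$ in step $t$, pulled back by the masks. Let $e(g,t)$ be the error made in crossing $g$ in step $t$, in the direction $\epsilon_t$, pulled back to the unmasked coordinate at the initial wire of $g$. These are fields on $\Delta^2$ and on $\dom g$. They are $\Lambda$-periodic in $t$ and do not depend on $\pi$. With $S'_t:=\min(S_{t-1},S_t)$,
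$$\mathbf M^*E_v(\tilde\pi)=\sum_{t=1}^{\Lambda}\sum_{j=0}^{L-1}\Big(\pi_{j+S_{t-1}}^*\,e(q_{j+S_{t-1}},t)+\pi_{j+S'_t}^*\,e(g_{j+S'_t},t)\Big).$$
We apply the identity $\sum_{j<L}b_{j+S}=\sum_{j<L}b_j+\sum_{j<S}(b_{L+j}-b_j)$. If $p$ is marked, then $\pi_j=\id$ and $\pi_{L+j}=\pi$ for $j\leq\Lambda$. The boundary terms thus add up to $\pi^*\alpha_{p'}-\alpha_p$, where
$$\alpha_p:=\sum_{t=1}^\Lambda\Big(\sum_{j<S_{t-1}}e(q_j,t)+\sum_{j<S'_t}e(g_j,t)\Big)$$
involves only the blanks following $p$. What remains is the error of $\pi$ for the family which assigns to $g:q\to q'$ the field $e(q)+e(g)$, where $e(\cdot):=\sum_{t=1}^\Lambda e(\cdot,t)$.

\medskip
{\bf Step 3: summing over a period.} Let $g$ be a non-blank edge with letter $a$, acting on $x$ say. Fix $s$, and sum over the times at which $(\kappa_1,\kappa_2)\in\mathcal C_1^{s_1}\times\mathcal C_2^{s_2}$. All these steps use the same call, and we treat its three parts in turn.

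The entry is a path independent of $t$. Its error is a field $h$ on $\Delta^2$ with $\|h\|\leq\ell^K2^{\ell^2}\|v\|$. Its contribution is
$$\sum_{\kappa_1\in\mathcal C_1^{s_1}}\ \sum_{\kappa_2\in\mathcal C_2^{s_2}}(M_{\kappa_1}\times M_{\kappa_2})^*h,$$
or the pull-back of this sum by $g$. Apply Lemma \ref{lem:null} to the first component in the variable $x$, and to the second component in the variable $y$. The sum has norm at most $\Lambda2^{-n}\|h\|$, which is negligible since $n>\ell^3$. The same argument applies to the exit, once its error is pulled back by $\Xi$.

The body is a path which depends only on $a$, on the direction $s_1s_2$ and on $\kappa_1$. It does not depend on the position of $g$ in $\mathsf Q$, because the subroutine is shared. It acts on $x$ alone and is valid for every value in $\Delta$ of the second coordinate. Pull its error back to the unmasked variable $x$ at the initial wire of $g$. By Lemma \ref{lem:reader}, we obtain a field $(h_1,h_2)$ on $\dom g$ of norm at most $\ell^K\|v\|$. The body contributes to $e(g,t)$ the field
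$$\Big(h_1\big(x,\Xi M_{\kappa_2}(y)\big),\ \big(M_{\kappa_2}^*\Xi^*h_2(x,\cdot)\big)(y)\Big).$$
Since $|\Xi|\leq8\cdot2^{-\ell^2}$, the first component differs negligibly from $h_1(x,0)$. The sum of the second component over $\kappa_2\in\mathcal C_2^{s_2}$ is negligible by Lemma \ref{lem:null}.

Hence, up to a negligible term, $e(g)=(h_a(x),0)$, where $h_a$ is moderate and depends only on the letter $a$. Letters acting on $y$ are symmetric. If $g$ is blank, the argument used for the entry shows that $e(g)$ is negligible.

The ticks are treated in the same way. Over a period, each entry and each exit of a call to $\mathrm{Tick}_i$ at $q$ is used exactly once for each pair of masks in a product $\mathcal C_1^{s_1}\times\mathcal C_2^{s_2}$. For a given call and a given path through the body, the passive mask runs through a full set $\mathcal C_j^\pm$. So, up to a negligible term, $e(q)=(\eta_1(x),\eta_2(y))$ with $\eta_1,\eta_2$ moderate and independent of $q$. The family $e(q)+e(g)$ is therefore separated up to a negligible term.
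\end{proof}

\section{A universal flowchart}\label{sec:univ}

The flowchart $\mathsf T=\mathsf T(\mathsf U,\ell)$ is much larger than $\mathsf U$, but it has a short description. We use this to choose $\mathsf U$ so that it simulates $\mathsf T(\mathsf U,\ell)$ for all large $\ell$.

\subsection{Computing the wiring}

A \emph{tape} is a string ${\vdash}\,b_1\cdots b_\ell\,{\dashv}$ with $b_j\in\{0,1\}$. The tape of an instruction of $\mathsf T$ consists of a description of $\mathsf U$ and the name of the instruction, both in a fixed self-delimiting code, followed by zeros. The tape of the source has the empty name.

We encode each of the four symbols by two signs. When a head scans a cell of the tape, we \emph{store} the tape by pushing the symbols left of the head on $x$ and those right of the head on $y$, the nearest ones last. If the head is on $\vdash$, nothing is pushed on $x$; if it is on $\dashv$, nothing is pushed on $y$. Accordingly, we call $\vdash$ and $\dashv$ the \emph{markers} of $x$ and of $y$.

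Let $\Theta_*$ be the word that stores the tape of the source, with the head on $\vdash$. We complete Definition \ref{def:Q} by setting
\begin{equation}\label{eq:psi}
\psi:=\Theta_*\,\mathbf M .
\end{equation}

The \emph{wiring} of $\mathsf T$ is the partial map which sends an output of an instruction, or the source, to the input attached to the same wire. It is injective.

\begin{lem}\label{lem:algo}
The instructions of $\mathsf T(\mathsf U,\ell)$ can be given names of $O(\log\ell)$ bits so that a single algorithm, given $\mathsf U$ and $\ell$, recognizes the names, finds the types and computes the wiring in space $O(\log\ell)$. The implied constants depend on $\mathsf U$.
\end{lem}

\begin{proof}
We built $\mathsf T$ from $\mathsf U$ and finitely many fixed words by a bounded number of operations of the following kinds: concatenating, inverting, taking a row or a family of at most $\ell^K$ indexed copies of a piece, and forming a complete binary tree of depth $O(\log\ell)$. Name an instruction by its tuple of indices. Passing to a neighbouring instruction then requires only arithmetic on a bounded number of integers of size at most $\ell^K$. Two further data enter through $\psi$. The bits of the tape of the source are read off the description of $\mathsf U$, and the origin of time is found by running through the partial sums of the $\epsilon_t$ with counters of the same size.
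\end{proof}

We implement this algorithm by a deterministic one-tape Turing machine which never leaves the tape, and never erases or creates a marker. It finds $\ell$ by measuring the tape. We normalize it as follows.
\begin{itemize}
\item There is an \emph{initial} state for each output of each type of instruction, and one for the source. No rule enters such a state. Exactly one rule leaves it, and this rule applies on the marker of the active coordinate (on $\vdash$ for the source).
\item There is a \emph{final} state for each input of each type. No rule leaves it, and exactly one rule enters it.
\item Started in an initial state with a matching tape, the machine computes the wiring. It ends in the resulting final state, with the tape of the resulting instruction, and with the head on the marker of that instruction's active coordinate. If the tape does not match, if the wiring is undefined, or if space runs out, it reaches no final state.
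\end{itemize}
This machine depends neither on $\mathsf U$ nor on $\ell$. For fixed $\mathsf U$ and large $\ell$, space does not run out.

\subsection{The flowchart $\mathsf U$}

We follow \cite{LMT}. A \emph{move} is a rule $e$ of the machine, or a rule run backwards, written $\bar e$. Fix a cyclic order on the moves. For each state $s$, symbol $b$ and move $e$, take two wires $(s,b,e)^{\rm in}$ and $(s,b,e)^{\rm out}$. The flowchart $\mathsf U$ has four parts.

\medskip
{\bf Crossing.} Suppose that the rule $e$, in state $s$ and scanning $b$, writes $b'$, moves right and enters the state $s'$. From $(s,b,e)^{\rm out}$, push $b'$ on $x$, pop a symbol $b''$ from $y$, and arrive at $(s',b'',\bar e)^{\rm in}$. The inverse of this flowchart leads from the wires $(s',b'',\bar e)^{\rm out}$ to $(s,b,e)^{\rm in}$. Rules that move left are symmetric, and rules that do not move the head use a blank.

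\medskip
{\bf Turning.} Let $s$ be neither initial nor final. From $(s,b,e)^{\rm in}$, pop a symbol from $x$ unless $b={\vdash}$, and a symbol from $y$ unless $b={\dashv}$. The state and the scanned symbol, together with these neighbours, determine which moves are possible. If $e$ is one of them, let $e'$ be the next possible one in the cyclic order. Continue into the tree of joins that pushes the neighbours back and ends at $(s,b,e')^{\rm out}$. For fixed neighbours $e\mapsto e'$ is injective, so no wire is used twice.

\medskip
{\bf Shared instructions.} Take one instruction of each type. Attach each input to $(s,b,\bar e)^{\rm in}$, where $s$ is the corresponding final state, $b$ the marker and $e$ the rule entering $s$. Attach each output to $(s,b,e)^{\rm out}$, where $s$ is the corresponding initial state, $b$ the marker and $e$ the rule leaving $s$. The analogous wire for the initial state of the source is the source $q_*$ of $\mathsf U$.

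\medskip
{\bf A loop.} Add two more wires, joined into a cycle by the letters $C_1$ and $C_2$.

\medskip
From now on $\mathsf U$ is this flowchart, and $\mathsf T=\mathsf T(\mathsf U,\ell)$. Let $p$ be a wire of $\mathsf T$ attached to an output of an instruction. We denote by $o(p)$ the corresponding output wire of the shared instruction of the same type. We denote by $\Theta_p$ the word that stores the tape of the instruction on its passive coordinate. For the source $p$ of $\mathsf T$, put $o(p)=q_*$ and $\Theta_p=\Theta_*$.

\begin{prop}\label{prop:U}
Let $\ell$ be large, and let $g:p\to p'$ be an edge of $\mathsf T$ with $p$ as above. There is a path $\check g$ from $o(p)$ to $o(p')$ in $\mathsf U$, valid on $\Theta_p(\dom g)$, with $\check g\,\Theta_p\equiv\Theta_{p'}\,g$. For $v\in\mathcal V(\mathsf U)$, the field $\Theta_p^*E_v(\check g)$ is moderate on $\dom g$, uniformly in $g$.
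\end{prop}

\begin{proof}
Consider the graph whose vertices are the configurations of the machine with tapes of length $\ell$, and whose edges are its steps. It has at most $e^{K\ell}$ vertices. The initial configuration given by $p$ leads to a final one. Every configuration has at most one successor and a final one has none. So their connected component is a tree, and all its vertices lead to this final configuration. The machine preserves the description of $\mathsf U$ and the wiring is injective, so the tree contains no other initial configuration.

Crossing and turning alternately is the usual walk around a plane tree. Started at the initial leaf, it visits every vertex before coming back, and so it reaches the final configuration within $2e^{K\ell}$ crossings. At every moment the point is the image of the original $z\in\Delta^2$ under $O(\ell)$ pushes, and only symbols that were pushed are ever popped. At the end, the tape of the instruction containing $g$ lies on the passive coordinate, and we are at the correct input of the shared instruction. That instruction then applies $g$.

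This defines $\check g$ and proves the equivalence. The error is a sum of at most $e^{K\ell}$ fields, each pulled back by a composition of $O(\ell)$ maps $P_\pm$. It is therefore moderate.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Number the wires of $\mathsf U$ by integers, and identify the copy of $\Delta^2$ carried by the wire $q$ with the \emph{cell} $(20q+\Delta)\times\Delta$. Let $X\subset\C^2$ be the union of the cells. Let $D\subset X$ be the union of the domains of the edges, each placed in the cell of its initial wire. These domains have disjoint closures.

For $v\in\mathcal V:=\mathcal V(\mathsf U)$, let $f_v:D\to\C^2$ be given on $\dom g$ by $g+Dg\cdot v_g$, in the coordinates of the two cells. This identifies $\mathcal V$ with $H^\infty(D,\C^2)$. We denote by $f_*$ the map with $v=0$.

\subsection{The linearized operator}

Let $o$ be the output wire of the shared blank. For a wire $q$ of $\mathsf U$, let $p=\hat q$ and put
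$$\chi_q:=\Theta_{\tilde p}\,\mathbf M\,\mathbf C .$$
This map is injective on $2\Delta^2$ and takes values in the cell of $o$. The sets $\chi_q(\overline{\Delta}{}^2)$ are disjoint compact subsets of that cell, because distinct instructions have distinct tapes.

Let $g:q\to q'$ be an edge of $\mathsf U$. Apply Proposition \ref{prop:T} to the path $\hat g$ of Proposition \ref{prop:Q}, and then Proposition \ref{prop:U} to each edge of the result. We obtain a path $\pi_g$ from $o$ to $o$ in $\mathsf U$, valid on $\chi_q(\overline{\dom g})$. With $p'=\hat q'$, it satisfies
\begin{equation}\label{eq:sim}
\pi_g\,\Theta_{\tilde p}\,\mathbf M\equiv\Theta_{\tilde p'}\,\mathbf M\,\sigma(g),\qquad\text{and hence}\qquad \pi_g\circ\chi_q=\chi_{q'}\circ g .
\end{equation}
We let $r$ be equal on $\dom g$ to the length of $\pi_g$, and we define $\mathcal L:\mathcal V\to\mathcal V$ by
$$(\mathcal Lv)_g:=\chi_q^*E_v(\pi_g).$$
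We identify $\mathcal H^2$ with the subspace of coherent families in $\mathcal V$, so that $\mathcal T^2\subset\mathcal H^2\subset\mathcal V$.

\begin{prop}\label{prop:linear}
For large $\ell$ there are bounded linear maps $\alpha_q:\mathcal V\to H^\infty(2\Delta^2,\C^2)$ and a seminorm $|\cdot|$ on $\mathcal V$, equivalent to the distance to $\mathcal T^2$, such that
$$|\mathcal Lv-d\alpha(v)|\leq\tfrac12|v| .$$
\end{prop}

\begin{proof}
Let $v\in\mathcal V$. Proposition \ref{prop:U} turns $v$ into a moderate element of $\mathcal V(\mathsf T)$; we assign $0$ to the edges it does not cover, which are never used. Up to a coboundary and a negligible term, Proposition \ref{prop:T} turns this element into a moderate separated family $v'$. Proposition \ref{prop:Q} then gives
\begin{equation}\label{eq:general}
\mathcal Lv=\mathcal Jv+\mathcal Nv+d\alpha'(v).
\end{equation}
Here $(\mathcal Jv)_g=\mathbf C^*E_{\widehat{v'}}(\sigma(g))$ is coherent and moderate, and $\mathcal Nv$ is negligible. The fields $\alpha'_q(v)$ are pull-backs by $\mathbf C$ of bounded fields on $\Delta^2$, so they are bounded on $2\Delta^2$.

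If $v$ is coherent, the two equivalent words in \eqref{eq:sim} have the same error. By \eqref{eq:cocycle}, $\mathcal Lv$ is then the sum of $\big(\mathbf C^*E_v(\sigma(g))\big)_g$ and of the coboundary of the fields $\mathbf C^*E_v(\Theta_{\tilde p}\mathbf M)$. Proposition \ref{prop:subst}, applied in each coordinate, gives
\begin{equation}\label{eq:coherent}
\mathcal Lv=\mathcal Ev+\tau v+d\alpha''(v)\qquad(v\in\mathcal H^2),
\end{equation}
where the fields $\alpha''_q(v)$ are again bounded on $2\Delta^2$.

For each $a\in\mathcal A$ and each coordinate, choose an edge of $\mathsf U$ with that label. Take the active component of its field and set the passive variable equal to $0$. This defines a projection $\Pi:\mathcal V\to\mathcal H^2$, bounded independently of $\ell$. Put $v^\perp:=v-\Pi v$ and
$$\alpha(v):=\alpha''(\Pi v)+\alpha'(v^\perp),\qquad|v|:=\dist_{\mathcal H^2}(\Pi v,\mathcal T^2)+\Gamma\|v^\perp\| .$$
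By \eqref{eq:general} and \eqref{eq:coherent}, we have $\mathcal Lv-d\alpha(v)=(\mathcal E+\tau)\Pi v+(\mathcal J+\mathcal N)v^\perp$. Since $\mathcal E$ vanishes on $\mathcal T^2$ and $\mathcal J$ takes values in $\mathcal H^2$,
$$|\mathcal Lv-d\alpha(v)|\leq\tfrac14\dist_{\mathcal H^2}(\Pi v,\mathcal T^2)+K\big(\|\mathcal J\|+\|\mathcal N\|+\Gamma\|\mathcal N\|\big)\|v^\perp\| .$$
It suffices to take $\Gamma:=4K(\|\mathcal J\|+1)$, and $\ell$ so large that $\|\mathcal N\|\leq\min(1,\frac1{4K})$.
\end{proof}

\subsection{Conclusion}

We now fix $\ell$. For small $\theta\in\C^6$, let $f_{v(\theta)}$ be the map obtained by using, in each of the two coordinates, a modified alphabet and its exact inverses. Then $v(0)=0$, and $Dv(0)$ is an isomorphism onto $\mathcal T^2$. Let $\mathcal W$ be a closed complement of $\mathcal T^2$ in $\mathcal V$, on which $|\cdot|$ is an equivalent norm. The map $(\theta,w)\mapsto v(\theta)+w$, with $w\in\mathcal W$, is a system of local coordinates near $0$.

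Let $\chi_q^\theta$ be the word $\chi_q$ evaluated in the modified alphabets. For $f=f_{v(\theta)+w}$, define $H_f$ near the closed cell of $q$ by
$$H_f:=\chi_q^\theta\circ\big(\id+\alpha_q(w)\big).$$
The path $\pi_g$ is valid on the compact set $\chi_q(\overline{\dom g})$. So for small $(\theta,w)$, the map $H_f$ is injective near $\overline X$, and $\mathcal Rf=H_f^{-1}\circ f^r\circ H_f$ is defined on $D$. It involves only the values of $f$ on a fixed compact subset of $D$. By the Cauchy estimates, $\mathcal R$ is a holomorphic map from a neighbourhood of $0$ in $\mathcal V$ to $\mathcal V$.

By \eqref{eq:sim} and Proposition \ref{prop:subst}(2), $\mathcal R$ fixes every point $(\theta,0)$. Its derivative at the origin in a direction $w\in\mathcal W$ is $\mathcal Lw-d\alpha(w)$. Write $\mathcal R(\theta,w)=(\theta',w')$. By Proposition \ref{prop:linear} and the continuity of the derivative, there is $A>0$ such that near the origin
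$$|w'|\leq\tfrac34|w|,\qquad\|\theta'-\theta\|\leq A|w| .$$
For every small $\delta>0$, the open set
$$\mathcal U:=\{\|\theta\|+4A|w|<\delta\}$$
is therefore mapped into itself, and each orbit in it converges exponentially fast to a point $(\theta_\infty,0)$.

It remains to find polynomials in $\mathcal U$. The part of $\overline D$ in a given closed cell is a product of two compact sets with connected complements. Near it, each component of $f_*$ is the sum of a holomorphic function of $x$ and one of $y$. By Runge's theorem, $f_*$ is approximated there by a polynomial map $F_q$. By Runge's theorem again, there are polynomials $\lambda_q(x)$ arbitrarily close to $1$ on $20q+\overline\Delta$ and to $0$ on the other such disks. Then $\sum_q\lambda_qF_q$ approximates $f_*$ on $\overline D$. This proves the Main Theorem. \qed

\section{Wandering domains and attracting cycles}\label{sec:wd}

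We will use only the following properties, together with the invariance of $\mathcal U$.

\begin{lem}\label{lem:props}
If $\delta$ is small enough, there are a compact set $D_0\subset D$, a domain $B\subset D$ and an integer $r_*\geq1$ such that for all $f\in\mathcal U$:
\begin{enumerate}
\item $H_f(X)$ lies in a fixed compact subset of the cell of $o$;
\item for $z\in D$, the points $f^i(H_f(z))$ with $0\leq i<r(z)$ lie in $D_0$, and one of them is outside the cell of $o$;
\item $f^{r_*}$ is defined on $B$, and $f^{r_*}(B)\subset H_f(B)$;
\item $f$ has an attracting cycle in $D$.
\end{enumerate}
\end{lem}

\begin{proof}
Properties (1) and (2) hold by construction. The loop of $\mathsf U$ gives $f_*$ an attracting cycle of period two, and this cycle persists.

For (3), consider the path in $\mathsf Q$ from the source to $\hat q_*$. It spells $I^\sharp\mathbf C\psi\mathbf C$ and is valid on $\Delta^2$. By Propositions \ref{prop:T} and \ref{prop:U} and by \eqref{eq:psi}, it gives a path $\pi_*$ from $q_*$ to $o$ in $\mathsf U$, valid on $\psi(\Delta^2)$, with
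$$\pi_*\circ\psi=\chi_{q_*}\circ\psi\circ\mathbf C .$$
Let $r_*$ be its length, and let $B:=\psi(\frac12\Delta^2)$ in the cell of $q_*$. Then $f_*^{r_*}(\overline B)=\chi_{q_*}\psi(\frac14\overline\Delta{}^2)$ is a compact subset of $H_{f_*}(B)$. This inclusion persists under small perturbations.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:wd} and \ref{th:sinks}]
Let $F_0\in\mathcal U$ be a polynomial map, and let $d>\deg F_0$. For small $\epsilon\neq0$, the map $F_0+\epsilon(x^d,y^d)$ belongs to $\mathcal U$ and extends to an endomorphism of $\PP^2$ of degree $d$. So the set $\mathcal O_d$ of those $F\in\mathrm{End}_d(\PP^2)$ with $F(\overline D)\subset\C^2$ and $F|_D\in\mathcal U$ is non-empty. It is open.

Fix $F\in\mathcal O_d$. Put $f_j:=\mathcal R^j(F|_D)$, $H_j:=H_{f_j}$, and $H_{j,i}:=H_j\circ\dots\circ H_{i-1}$ for $i>j$. The map $H_j$ sends each orbit of $f_{j+1}$ in $X$ injectively into an orbit of $f_j$. By Lemma \ref{lem:props}(1) and (2), the latter contains points outside $H_j(X)$. Therefore:
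\begin{itemize}
\item[$(*)$] if the forward $f_{j+1}$-orbit of $z$ stays in $D$ and the $f_j$-orbit of $H_j(z)$ is a finite set, then the orbit of $z$ has strictly fewer points.
\end{itemize}

\medskip
{\bf Attracting cycles.} An attracting cycle of $f_{j+1}$ gives, through $H_j$, an attracting cycle of $f_j$. By $(*)$ the period increases strictly. Starting from the cycle of $f_j$ given by Lemma \ref{lem:props}(4), we obtain an attracting cycle of $F$ of period greater than $j$. This proves Theorem \ref{th:sinks}.

\medskip
{\bf The domain $B$ lies in the Fatou set.} We claim that for $i>j$ there is an integer $t_{j,i}\geq i-j$ such that $f_j^{t_{j,i}}$ is defined on $B$ and
$$f_j^{t_{j,i}}(B)\subset H_{j,i}(B).$$
For $i=j+1$ this is Lemma \ref{lem:props}(3). In general we argue by induction on $i-j$. First apply $f_j^{r_*}$ to enter $H_j(B)$, and then follow the image under $H_j$ of the first $t_{j+1,i}$ iterates of $f_{j+1}$. The total time is constant on $B$, because $B$ is connected and $r$ is locally constant.

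In particular, the $f_j$-orbit of $B$ stays in $D$ for every $j$. By Montel's theorem, $B$ lies in a Fatou component $\Omega$ of $F$.

\medskip
{\bf The component $\Omega$ is wandering.} Fix $b\in B$. By Lemma \ref{lem:props}(1) and a diagonal argument, there is a sequence of indices $i\to\infty$ along which $H_{j,i}(b)$ converges, for every $j$, to a point $z_j\in X$. Then $z_j=H_j(z_{j+1})$. By Lemma \ref{lem:props}(2), the $f_j$-orbit of $H_{j,i}(b)$ stays in $D_0$, and hence so does that of $z_j$.

The $F$-orbit of $z_0$ is an infinite set. Otherwise, by $(*)$, the cardinalities of the orbits of the $z_j$ would form an infinite strictly decreasing sequence.

By Lemma \ref{lem:props}(1), the maps $H_j$ contract the Kobayashi metrics of the cells by a uniform factor. So the diameter of $H_{0,i}(B)$ tends to $0$, and $F^{t_{0,i}}\to z_0$ on $B$ along our sequence. By normality and the identity principle, the same holds on $\Omega$.

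Suppose that $F^a(z)=F^{a'}(z')$ with $z,z'\in\Omega$ and $a\neq a'$. Applying $F^{t_{0,i}}$ and passing to the limit gives $F^a(z_0)=F^{a'}(z_0)$, a contradiction. So the sets $F^a(\Omega)$ are pairwise disjoint. Any ball contained in $B$ satisfies Theorem \ref{th:wd}.
\end{proof}

\section{Proof of Theorem \ref{th:high}}\label{sec:high}

Write the points of $\C^k$ as $(z,z')\in\C^2\times\C^{k-2}$, and replace $X$, $D$ and $B$ by their products with $\D^{k-2}$. The model map is now $(z,z')\mapsto(f_*(z),0)$. A nearby map can be written uniquely as
$$F(z,z')=\big(f(z)+a(z,z'),\ b(z,z')\big),\qquad a(z,0)=0,$$
with $f$ close to $f_*$ and $a,b$ small.

The last edge of every path $\pi_g$ is the shared blank. Let $b_I$ be the restriction of $b$ to the domain of that edge, in the coordinates of its cell. For a small fixed $\epsilon>0$, define on the cell of $q$
$$H_F(z,z'):=\big(H_f(z),\ \epsilon z'+b_I(\chi_q(z),0)\big),$$
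and put $\mathcal RF:=H_F^{-1}\circ F^r\circ H_F$. As before, $\mathcal R$ is holomorphic near the model map, and it fixes the maps $(f_{v(\theta)},0)$.

We compute its derivative at the model map. Along an unperturbed return, the last $k-2$ coordinates equal $\epsilon z'$ at time $0$ and vanish afterwards. A variation of $f$ has the same effect as in Section \ref{sec:main}. A variation $a$ acts only at the first step. Its effect is a variation of the same kind, of norm $O(\epsilon)\|a\|$ by the Schwarz lemma. A variation $b$ has no first-order effect on $z$, since the model map does not depend on $z'$. It changes the last $k-2$ coordinates of the arrival point by $b_I(\chi_{q'}(g(z)),0)$, and $H_F^{-1}$ removes exactly this term.

For small $\epsilon$, the derivative therefore contracts the variables $(w,a,b)$ by a factor $\frac12$. As in Section \ref{sec:main}, the model map has arbitrarily small $\mathcal R$-invariant neighbourhoods $\mathcal U$. Lemma \ref{lem:props} holds on them, and the arguments of Section \ref{sec:wd} apply to every endomorphism of $\PP^k$ or automorphism of $\C^k$ whose restriction lies in $\mathcal U$. This proves the first assertion.

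For the second, we need a polynomial automorphism in $\mathcal U$. Choose additional translates of $\Delta$ in the $x$-plane, with disjoint closures, one for each edge of $\mathsf U$. On $D$, the map $f_*$ is the composition of three piecewise holomorphic maps, each of which changes only one coordinate. The first applies the $x$-part of an edge and moves $x$ to the disk of that edge. The second applies the $y$-part. The third moves $x$ to the cell of arrival.

As in Section \ref{sec:main}, these three maps can be approximated by polynomial maps of the form $(p(x,y),y)$ or $(x,p(x,y))$. Replace a map of the first form by the polynomial automorphism
$$(x,y,z'_1,z'_2,\dots,z'_{k-2})\mapsto\big(p(x,y)+\eta z'_1,\ y,\ \eta x,\ \eta z'_2,\dots,\eta z'_{k-2}\big),$$
and treat the second form symmetrically. If the approximations are good enough and $\eta\neq0$ is small enough, the composition of the three automorphisms lies in $\mathcal U$. \qed

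\end{document}
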